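\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\CS}{\mathcal S}
\newcommand{\CM}{\mathcal M}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

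\title[Universal windows for full Gabor frames]{Universal windows for full Gabor frames and a Lyubarskii--Seip type theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d$ we find $n\le C^d$ Schwartz functions with the following property. A uniformly separated set in $\R^{2d}$ has lower Beurling density greater than one exactly when one of these functions can be assigned to each of its points so as to produce a Gabor frame. It has upper density less than one exactly when some assignment produces a Riesz sequence. Liu, Ma and Zheng obtained such full Gabor systems for repetitive aperiodic Delone sets of finite local complexity, with windows depending on the set and no bound on their number. We remove all of these restrictions. The proof combines an entropy estimate for random windows with a selection theorem of Rado type for localized positive operators.
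\end{abstract}

\maketitle

\section{Introduction}
A basic question in time-frequency analysis is how far the density of a point set determines the Gabor systems that it can carry. For $z=(x,\omega)\in\R^{2d}$ let $\pi(z)g(t)=e^{2\pi i\omega t}g(t-x)$. Given a discrete set $\Lambda\subset\R^{2d}$ and windows $\vec g=(g_1,\dots,g_n)$, the \emph{multi-window Gabor system}
\[G(\Lambda,\vec g)=\{\pi(\lambda)g_i:\lambda\in\Lambda,\ 1\le i\le n\}\]
uses every window at every point. In the terminology of \cite{LMZ}, the \emph{full Gabor system} of a partition $\Lambda=\bigsqcup_{i=1}^n\Lambda_i$ is
\[G_F(\Lambda,\vec g)=\{\pi(\lambda)g_i:\lambda\in\Lambda_i,\ 1\le i\le n\}.\]
It has one vector per point, so its redundancy is the density of $\Lambda$ whatever $n$ may be. A family $(e_\lambda)$ in $L^2(\R^d)$ is a \emph{frame} if $\sum|\langle f,e_\lambda\rangle|^2\asymp\|f\|_2^2$, and a \emph{Riesz sequence} if $\|\sum c_\lambda e_\lambda\|_2\asymp\|c\|_2$. We write $D^-(\Lambda)$ and $D^+(\Lambda)$ for the lower and upper Beurling densities.

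For $d=1$, one window serves all uniformly separated sets. By the theorems of Lyubarskii \cite{Ly}, Seip \cite{Se} and Seip--Wallst\'en \cite{SW}, the Gaussian gives a frame precisely when $D^-(\Lambda)>1$ and a Riesz sequence precisely when $D^+(\Lambda)<1$.

For $d\ge2$ the strict inequalities remain necessary for windows in Feichtinger's algebra \cite{GOR}, but they are no longer sufficient. Jakobsen and Luef \cite{JL} and Enstad, Thiel and Vilalta \cite{ETV} constructed well-localized windows for large classes of lattices. On the other hand, de Dios Pont, Liehr and Taylor \cite{DLT} showed that the lattice $\Z^{2d-1}\times\frac12\Z$, of density two, carries a frame with $n$ Schwartz windows only if $n>d/2$. The lattice case is now completely classified; see Caragea and Pfander \cite{CP}.

Beyond lattices, the closest earlier result is due to Liu, Ma and Zheng \cite[Theorem A]{LMZ}. They consider a repetitive aperiodic Delone set $\Lambda$ of finite local complexity. Using twisted groupoid $C^*$-algebras, they prove that $\Lambda$ carries a full Gabor frame with Schwartz windows if and only if $D^-(\Lambda)>1$, together with the dual statement for Riesz sequences. Their windows depend on $\Lambda$, and the argument does not bound how many are needed.

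We show that no structure on $\Lambda$ is required, that the number of windows depends on the dimension alone, and that the windows can be fixed before the set is given.

\begin{thmA}
There is an absolute constant $C$ such that for every $d\ge1$ there exist $n\le C^d$ and $\vec g\in\CS(\R^d)^n$ with the following property. For every uniformly separated set $\Lambda\subset\R^{2d}$:
\begin{enumerate}
\item $D^-(\Lambda)>1$ if and only if there is a partition $\Lambda=\bigsqcup_{i=1}^n\Lambda_i$ for which $G_F(\Lambda,\vec g)$ is a frame for $L^2(\R^d)$;
\item $D^+(\Lambda)<1$ if and only if there is a partition $\Lambda=\bigsqcup_{i=1}^n\Lambda_i$ for which $G_F(\Lambda,\vec g)$ is a Riesz sequence.
\end{enumerate}
Such tuples form a residual subset of $\CM^n$, where $\CM\subset\CS(\R^d)$ is the space defined in \eqref{eq:M}.
\end{thmA}

Uniform separation can be dropped at the price of more windows. A set carrying a full Gabor frame with nonzero windows is a finite union of uniformly separated sets \cite{CDH}, and so is any set with $D^+(\Lambda)<1$. Hence the next statement settles the existence problem for all point sets.

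\begin{cor}\label{cor:all}
If $\Lambda$ is a union of $m$ uniformly separated sets, then the equivalences \textup{(i)} and \textup{(ii)} hold for $\Lambda$ with a tuple of $mn$ Schwartz windows.
\end{cor}

Linear growth in $m$ cannot be avoided (Remark \ref{rmk:m}). By \cite{DLT}, neither can growth in $d$: the least $n$ in Theorem A satisfies $d/2<n\le C^d$. We do not determine its order of growth.

The ``if'' parts of Theorem A are the Balian--Low type theorem of \cite{LMZ}. For the other direction, we first find windows for which $G(\Gamma,\vec g)$ is a frame whenever the density of $\Gamma$ exceeds a small constant. These frames are highly redundant. The main task is to discard all but one window at each point without losing anything in the density condition. We do this by the following theorem, which does not involve time-frequency analysis.

Write $[n]=\{1,\dots,n\}$. An \emph{$r$-selector} is a subset of $\Lambda\times[n]$ with exactly $r$ elements over each $\lambda\in\Lambda$. An operator on $\ell^2(\Lambda\times[n])$ has \emph{propagation at most $w$} if its matrix entries vanish whenever $|\lambda-\mu|>w$. A bounded operator is \emph{localized} if, for some $c>0$ and all large $w$, it is within $\exp(-w^c)$ in norm of an operator of propagation at most $w$. We denote coordinate projections by $1_\Sigma$. For $B\subset\R^{2d}$, we abbreviate $1_{(\Lambda\cap B)\times[n]}$ to $1_B$.

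\begin{thm}\label{thm:select}
Let $\Lambda\subset\R^{2d}$ be uniformly separated, let $H$ be a localized positive operator on $\ell^2(\Lambda\times[n])$, and let $r\in[n]$. Suppose there are $a,\delta\in(0,1)$ such that, for each finite $B\subset\Lambda$, the compression of $H$ to $\ell^2(B\times[n])$ has at most $(r-\delta)\#B$ eigenvalues below $a$. Then $H+1_\Sigma$ is invertible for some $r$-selector $\Sigma$.
\end{thm}

This is a stable form of Rado's theorem on independent transversals \cite{Ra}. Selector theorems derived from the solution of the Kadison--Singer problem \cite{MSS,BL,Bo} need no localization, but they assume bounds on the norms of the individual vectors. Theorem \ref{thm:select} assumes only a rank condition, at an arbitrarily small level $a$. This is what allows us to reach density one with no control of the frame bounds.

\subsection*{Outline of the paper} Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:multi} constructs the windows. Section \ref{sec:rank} shows that they satisfy the rank condition of Theorem \ref{thm:select}, and Section \ref{sec:select} proves that theorem. Theorem A and Corollary \ref{cor:all} are deduced in Section \ref{sec:full}.

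\section{Preliminaries}\label{sec:prelim}
We write $\#B$ for cardinality and $|U|$ for Lebesgue measure. The orthogonal projection onto a subspace $E$ is $P_E$, and $P^\perp=1-P$.

\subsection{Time-frequency analysis}
Our reference is \cite{G}. Unimodular factors affect neither frames nor Riesz sequences, so from now on we replace $\pi(x,\omega)$ by $e^{-\pi ix\omega}\pi(x,\omega)$. Then
\[\pi(z)\pi(z')=e^{\pi i[z,z']}\pi(z+z'),\qquad [z,z']=\omega x'-x\omega'.\]
Let $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$ and $Vf(z)=\langle f,\pi(z)\varphi\rangle$, so that $|V\varphi(z)|=e^{-\pi|z|^2/2}$. The modulation space $M^p$ is normed by $\|Vf\|_p$, and $\langle f,g\rangle=\int Vf\,\overline{Vg}$ for $f\in M^\infty$ and $g\in M^1$. The function $e^{\pi|z|^2/2}Vf(z)$ is entire in $x-i\omega$. Hence $Vf$ has an entire extension to $\C^{2d}$, which satisfies
\begin{equation}\label{eq:entire}
|Vf(y+\xi)|\le Ce^{C|y||\xi|}\|f\|_{M^\infty}\qquad(y\in\R^{2d},\ \xi\in\C^{2d},\ |\xi|\le1).
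\end{equation}

Our windows lie in the Hilbert space
\begin{equation}\label{eq:M}
\CM=\Big\{g\in L^2(\R^d):\ \|g\|_\CM^2=\int|Vg(z)|^2e^{2|z|^{1/2}}dz<\infty\Big\},
\end{equation}
which embeds continuously in $\CS(\R^d)$. By the inversion formula, the functions $g$ for which $Vg$ has Gaussian decay are dense in $\CM$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:decay}
|\langle\pi(z)g,\pi(z')h\rangle|\le\|g\|_\CM\|h\|_\CM\,e^{-|z-z'|^{1/2}}.
\end{equation}
When $\vec g$ is fixed, $C_\Gamma f=(\langle f,\pi(\gamma)g_i\rangle)_{\gamma\in\Gamma,i\in[n]}$ denotes the analysis operator of $G(\Gamma,\vec g)$.

\subsection{Point sets and weak limits}
A set is \emph{$\alpha$-separated} if distinct points are at distance at least $\alpha$ in the maximum norm. It is \emph{uniformly separated} if this holds for some $\alpha>0$. An \emph{$L$-cell} is a cube $Lk+[0,L)^{2d}$ with $k\in\Z^{2d}$. The \emph{density of $\Gamma$ in a cell} $Q$ is $\#(\Gamma\cap Q)/|Q|$. The Beurling densities $D^-$ and $D^+$ are the limits, as $L\to\infty$, of the infimum and supremum of this ratio over all cubes of side $L$.

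Weak convergence of sets means local Hausdorff convergence. Every sequence of $\alpha$-separated sets has a weakly convergent subsequence.

\begin{thm}[{\cite[Theorems 7.2 and 7.7]{LMZ}, extending \cite{GOR}}]\label{thm:known}
Let $\Lambda$ be a finite union of uniformly separated sets, and let $g_1,\dots,g_n\in M^1$ be nonzero.
\begin{enumerate}
\item $G(\Lambda,\vec g)$ is a frame if and only if $C_\Gamma$ is injective on $M^\infty$ for every weak limit $\Gamma$ of translates of $\Lambda$.
\item If some $G_F(\Lambda,\vec g)$ is a frame, then $D^-(\Lambda)>1$. If some $G_F(\Lambda,\vec g)$ is a Riesz sequence, then $D^+(\Lambda)<1$.
\end{enumerate}
\end{thm}

We also need the large sieve inequality. If $\Gamma$ is $1/R$-separated and $Q$ is an $R$-cell, then
\begin{equation}\label{eq:sieve}
\int_Q\Big|\sum_{\gamma\in\Gamma}a_\gamma e^{2\pi i[\gamma,y]}\Big|^2dy\le C^d|Q|\sum_{\gamma\in\Gamma}|a_\gamma|^2
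\end{equation}
with $C$ absolute. It follows by majorizing the indicator of $Q$ by a product of Fej\'er kernels.

\subsection{Random matrices and near-critical values}
We use the matrix Chernoff and Hoeffding inequalities \cite[Theorems 1.1 and 1.3]{Tr}. Let $X_j$ be independent positive semidefinite $N\times N$ matrices. If $\|X_j\|\le1/r$ and $\|\sum\E X_j\|\le K$, then
\begin{equation}\label{eq:chernoff}
\mathbb P\big(\|\textstyle\sum X_j\|\ge t\big)\le N(eK/t)^{rt}\qquad(t\ge eK).
\end{equation}
If $X_1,\dots,X_p$ are identically distributed and $\|X_j\|\le1$, then
\begin{equation}\label{eq:hoeffding}
\mathbb P\big(\|\tfrac1p\textstyle\sum X_j-\E X_1\|\ge t\big)\le2Ne^{-pt^2/8}.
\end{equation}

The next lemma is a simple case of Yomdin's quantitative Sard theorem \cite{Yo}.

\begin{lem}\label{lem:sard}
Let $\Phi$ be a polynomial map of degree at most $s$, $s\ge2$, from $\R^m$ to a Hilbert space, and let $t>0$. Then $\{\Phi(x):|x|\le1,\ \|\nabla\Phi(x)\|\le t\}$ is covered by $s^{C_m}$ sets of diameter at most $s^{C_m}t$.
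\end{lem}
\begin{proof}
The relevant points $x$ form the projection of the zero set of
\[(|x|^2+u^2-1)^2+(t^{-2}\|\nabla\Phi(x)\|^2+v^2-1)^2,\qquad(x,u,v)\in\R^{m+2}.\]
This polynomial has degree at most $4s$, and its zero set lies in the ball of radius $2$. Such a set has $O_m(s^{m+2})$ connected components \cite{Mi}, each of geodesic diameter $O_m(s^{m+1})$ \cite{DK}. Integrate $\nabla\Phi$ along paths in each component.
\end{proof}

\section{Multi-window frames on all sets of a prescribed density}\label{sec:multi}

\begin{defn}
A tuple $\vec g\in\CM^n$ is \emph{$\sigma$-universal} if $G(\Gamma,\vec g)$ is a frame for every uniformly separated $\Gamma$ with $D^-(\Gamma)>\sigma$.
\end{defn}

\begin{prop}\label{prop:multi}
There is an absolute constant $C_0$ such that, for $0<\sigma\le1$ and $n\ge C_0^d\sigma^{-4}$, the $\sigma$-universal tuples are residual in $\CM^n$.
\end{prop}

The proof is a dimension count. Suppose the shifts of $f\in M^\infty$ along $\Gamma$ have numerical rank $k$. Then orthogonality to them imposes $k$ conditions on each window, whereas we show that such $f$ depend on only $O(k)$ parameters. For finite tensors, an exact count of this kind underlies the comparison of slice rank with geometric rank in \cite{CM,AKZ}.

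\subsection{Weighted time-frequency shifts}
Fix an integer $R\ge2$ and put $m_0=\lceil\sigma R^{2d}\rceil$. Call $\Gamma$ \emph{admissible} if it is $1/R$-separated and has exactly $m_0$ points in each $R$-cell.

Let $v(t)=(1+|t|)e^{-|t|}$, so that $(v*v)(t)=\frac16(|t|^3+6t^2+15|t|+15)e^{-|t|}$. Both functions decrease in $|t|$ and have $1$-Lipschitz logarithms. Moreover
\[\frac{v(a)v(b)}{(v*v)(a+b)}\le\frac{6(1+|a|)(1+|b|)}{(1+|a|+|b|)^3}.\]
For $x,y\in\R^{2d}$ define
\[\rho(y)=\prod_jv(y_j/R),\qquad w(y)=\prod_j(v*v)(y_j/R),\qquad\kappa(x,y)=\frac{\rho(x)\rho(y)}{w(x+y)}.\]
Then $\rho\le1$, the kernel $\kappa$ is symmetric, and
\begin{equation}\label{eq:kappa}
\int\kappa(x,y-x)\,dx=R^{2d},\qquad\int\kappa(x,y)\,dx\le(12R)^{2d},\qquad\kappa(x,y)\le\prod_j\frac6{1+|x_j|/R}.
\end{equation}

In this section we identify $f\in M^\infty$ with $Vf$. Let $\CF$ be the closure of $M^\infty$ in $L^2(w)$, let $\CK=L^2(\rho)$, and put
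\[A_x=(\rho(x)/m_0)^{1/2}\pi(-x):\CF\to\CK,\qquad A(c)=\sum_\gamma c_\gamma A_\gamma.\]

\begin{lem}\label{lem:A}
Let $K=C^d/\sigma$ with a sufficiently large absolute constant $C$. For every admissible $\Gamma$ and every finitely supported $c$ on $\Gamma$,
\[e^{-4d}\le\sum_{\gamma\in\Gamma}A_\gamma^*A_\gamma\le K,\qquad\sum_{\gamma\in\Gamma}A_\gamma A_\gamma^*\le K,\qquad\|A(c)\|_\HS^2\le K\|c\|^2.\]
Also $\sum_{|\gamma|\le T}\|A_\gamma\|^2=O_{d,R}(\log^{2d}T)$ for $T\ge2$.
\end{lem}
\begin{proof}
The formula $V(\pi(-x)f)(y)=e^{-\pi i[x,y]}Vf(x+y)$ extends $A_x$ to all of $L^2(w)$. For this extension, $A_x^*A_x$ and $A_xA_x^*$ are multiplication by $\kappa(x,y-x)/m_0$ and by $\kappa(x,y)/m_0$. These vary by a factor at most $e^{4d}$ as $x$ moves in an $R$-cell. So all claims except the Hilbert--Schmidt bound follow from \eqref{eq:kappa}.

The value of $A(c)f$ at $y$ is $\langle f,\pi(y)\psi_y\rangle$, where
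\[\psi_y=\sum_\gamma\overline{c_\gamma}\,(\rho(\gamma)/m_0)^{1/2}e^{2\pi i[\gamma,y]}\pi(\gamma)\varphi.\]
Bessel's inequality in $L^2(w)$, followed by \eqref{eq:sieve} on each $R$-cell in the variable $y$, gives
\[\|A(c)\|_\HS^2\le\iint\frac{\rho(y)|V\psi_y(u)|^2}{w(u+y)}\,du\,dy\le C^d\sum_\gamma\frac{|c_\gamma|^2}{m_0}\iint\frac{\rho(\gamma)\rho(y)}{w(u+y)}e^{-\pi|u-\gamma|^2}du\,dy.\]
Since $w(u+y)\ge e^{-\|u-\gamma\|_1}w(\gamma+y)$, the last double integral is at most $C^d\int\kappa(\gamma,y)\,dy$. Now use \eqref{eq:kappa} and $m_0\ge\sigma R^{2d}$.
\end{proof}

\subsection{Sparse relations}
The following lemma produces a few short linear relations that nearly determine $f$. Its second moment step is in the spirit of Kashin and Razborov \cite{KR}.

\begin{lem}\label{lem:relations}
Let $K\ge1$ and $m\ge3$. Let $A_\gamma:\CF_0\to\CK$, $\gamma\in X$, be operators with $\#X\le m$ and $\dim\CF_0\le m$. Assume
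\[K^{-1}\le\sum A_\gamma^*A_\gamma\le K,\quad\sum A_\gamma A_\gamma^*\le K,\quad\|A(c)\|_\HS^2\le K\|c\|^2,\quad\sum\|A_\gamma\|^2\le b.\]
Let $W\subset\C^X$ be a subspace of dimension at most $k$, where $k\ge1$. Then there are $p=O_K(\log m)$ vectors $c^1,\dots,c^p\in W^\perp$ with the following properties.
\begin{enumerate}
\item $\|c^l\|^2\le4pm^2$, and the supports have $O_K((b+1)k\log^2m)$ elements in total.
\item For every finite-dimensional $Y\subset\CK$ there is a subspace $E\subset\CF_0$ with $\dim E\le CK^4(k+\dim Y)$ such that
\[\|f\|^2\le\|P_Ef\|^2+CK^4\max_l\|P_Y^\perp A(c^l)f\|^2\qquad(f\in\CF_0).\]
\end{enumerate}
Here $C$ is absolute.
\end{lem}
\begin{proof}
Put $r=8K^3k\log m$ and $p_\gamma=\min\{1,r(\|A_\gamma\|^2+1/m)\}$. Let $S\subset X$ contain each $\gamma$ independently with probability $p_\gamma$. Let $D$ be diagonal with entries $1_S(\gamma)p_\gamma^{-1/2}$. With $\xi$ an independent standard complex Gaussian vector, set
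\[c=DP_{DW}^\perp\xi\in W^\perp,\qquad A=A(c).\]

Let $T\subset\CF_0$ be a subspace of dimension $q\ge8K^4k$. Define a matrix $G$ by $\langle Gu,u\rangle=\|A(u)P_T\|_\HS^2$. Then $\|G\|\le K$, $q/K\le\tr G\le Kq$ and $G_{\gamma\gamma}\le q\|A_\gamma\|^2$. Hence
\[\E\|DGD\|_\HS^2\le\|G\|_\HS^2+\sum_{p_\gamma<1}G_{\gamma\gamma}^2/p_\gamma\le K^2q+Kq^2/r\le\frac{q^2}{4K^2k}.\]
It follows that
\begin{equation}\label{eq:second}
\E\tr(P_TA^*A)=\E\tr(P_{DW}^\perp DGD)\ge\tr G-\sqrt k\,\E\|DGD\|_\HS\ge\frac q{2K}.
\end{equation}

Let $\mathsf a=\|\sum_Sp_\gamma^{-1}A_\gamma^*A_\gamma\|$ and $\mathsf b=\|\sum_Sp_\gamma^{-1}A_\gamma A_\gamma^*\|$. The terms with $p_\gamma=1$ are deterministic, and the others have norm at most $1/r$. All act on fixed spaces of dimension at most $m^2$. So \eqref{eq:chernoff} gives $\E(\mathsf a^2+\mathsf b^2)\le CK^2$. Given $S$, we have $A=\sum\xi_\nu F_\nu$ with $\sum F_\nu^*F_\nu\le\mathsf a$ and $\sum F_\nu F_\nu^*\le\mathsf b$. By Wick's formula,
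\[\E_\xi(A^*A)^2=\Big(\sum_\nu F_\nu^*F_\nu\Big)^2+\sum_{\nu,\mu}F_\nu^*F_\mu F_\mu^*F_\nu\le\mathsf a^2+\mathsf a\mathsf b.\]
Thus $\E(A^*A)^2\le CK^2$.

Let $\phi(x)=x/(1+x)$, and note that $\phi(x)\ge\eta x-\eta^2x^2$ for $x\ge0$ and $0<\eta\le1$. Take $\eta$ to be a small multiple of $K^{-3}$. Then \eqref{eq:second} gives $\tr(P_T\E\phi(A^*A))\ge\beta q$, where $\beta$ is an absolute multiple of $K^{-4}$. As $T$ was arbitrary, $\E\phi(A^*A)$ has fewer than $8K^4k$ eigenvalues below $\beta$.

Take $p=\lceil C\beta^{-2}\log m\rceil$ independent copies $c^l$ of $c$. By Markov's inequality and \eqref{eq:hoeffding}, some outcome satisfies (i) and has
\[\Phi=\frac1p\sum_l\phi(A(c^l)^*A(c^l))\]
within $\beta/4$ of its mean.

Now fix $Y$. Since $\phi$ is operator monotone, $\phi(A^*A)-\phi(A^*P_Y^\perp A)$ is a positive contraction. By the resolvent identity its rank is at most $\dim Y$. As $\phi(x)\le x$, we obtain
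\[\frac1p\sum_lA(c^l)^*P_Y^\perp A(c^l)\ge\Phi-\Phi',\qquad\Phi'\ge0,\quad\tr\Phi'\le\dim Y.\]
The left side therefore has at most $8K^4k+4\beta^{-1}\dim Y$ eigenvalues below $\beta/2$. Let $E$ be the corresponding spectral subspace.
\end{proof}

\subsection{An entropy estimate}
Let $s$ be a large integer and $\eps=e^{-\sqrt s}$. In the rest of this section, $O^*(t)$ denotes a quantity of size at most $s^{O(1)}t$. The constants implied in $O$ and $O^*$ depend only on $d,\sigma,R$.

Let $Z_\nu$ be the derivative of $\pi(-x)$ with respect to $x_\nu$ at $x=0$. The commutation relations give
\begin{equation}\label{eq:cov}
\partial_\nu\pi(-x)=(Z_\nu+\ell_\nu(x))\pi(-x)
\end{equation}
with scalar linear functions $\ell_\nu$.

\begin{lem}\label{lem:smooth}
Suppose $\|f\|_{M^\infty}=O^*(1)$ and $|x|=O(s)$.
\begin{enumerate}
\item The norms in $\CK$ of $(1+|y|)^{d+1}Vf$ and of $Z_\nu f$ are $O^*(\|f\|_\CK+e^{-5s})$.
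\item If $|x'-x|\le\eta\le1$, then $\|A_{x'}f-A_xf\|_\CK=O^*(\eta(\|f\|_\CF+e^{-5s}))$.
\item On the ball $|x'-x|\le\eps$, the map $x'\mapsto\pi(-x')f\in\CK$ is within $e^{-5s}$ in $C^1$ norm of a polynomial of degree at most $s$.
\end{enumerate}
\end{lem}
\begin{proof}
The reproducing formula gives $|VZ_\nu f|\le C(1+|y|)(|Vf|*e^{-|\cdot|^2})$, and this convolution is bounded on $\CK$. Splitting the integrals at $|y|=C's$, with $C'$ large, proves (i). Part (ii) follows from (i), \eqref{eq:cov}, the uniform boundedness of $A_x$ and the Lipschitz property of $\log\rho$. By \eqref{eq:entire}, the map in (iii) is holomorphic and $O^*(1)$ on the complex ball of radius $s^{-2}$ about $x$. Cauchy's estimates for its Taylor series give (iii).
\end{proof}

Let $\CZ$ be the set of pairs $z=(f,\Gamma)$ with $\|f\|_{M^\infty}=1$ and $\Gamma$ admissible. Define $T_z:\ell^2(\Gamma)\to\CK$ by $T_zc=A(c)f$. Let $k_z(s)$ be the number of singular values of $T_z$ exceeding $e^{-s}$. For $k\ge1$ put
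\[k'=\lceil32^{-d}k\rceil,\qquad\CZ(s,k)=\{z\in\CZ:k_z(4s)=k,\ k_z(s)\ge k'\}.\]
We have $T_z\ne0$, and $k_z(s)=O(s^{2d})$ because $\|A_\gamma f\|_\CK^2=O(\rho(\gamma))$. So the inequality $k_z(4s)>32^dk_z(s)$ cannot hold for all large $s$. Consequently
\begin{equation}\label{eq:often}
\text{each $z\in\CZ$ lies in $\textstyle\bigcup_k\CZ(s,k)$ for infinitely many $s$.}
\end{equation}

\begin{prop}\label{prop:entropy}
There is an absolute constant $C_1$ with the following property. For all large $s$ and all $k\ge1$ there is a family $\mathcal N(s,k)$ of at most $\exp(C_1dK^4ks)$ tuples $(\psi_1,\dots,\psi_{k'})$ in the unit ball of $M^\infty$ such that:
\begin{enumerate}
\item each tuple satisfies $\|\sum a_i\psi_i\|_\CK\ge e^{-3s/2}\|a\|$ for all $a\in\C^{k'}$;
\item for each $(f,\Gamma)\in\CZ(s,k)$ there are a tuple and points $\mu_i\in\Gamma$ with $\|\psi_i-A_{\mu_i}f\|_\CK=O^*(e^{-3s})$ for all $i\le k'$.
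\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $\CZ(s,k)$ is nonempty, so $k=O^*(1)$.

\emph{Step 1: truncation.} Choose a constant $b_1$ with $\int_{|y|>b_1s}w\le e^{-10s}$. Let $\Theta$ be the compression to $\CF$ of multiplication by the indicator of $\{|y|\le b_1s\}$. Let $\CF_0$ be its spectral subspace for $[\frac12,1]$. The reproducing formula gives $|Vf(y)|^2w(y)=O(\|f\|_\CF^2)$, so $\dim\CF_0\le2\tr\Theta=O(s^{2d})$. Also
\begin{equation}\label{eq:trunc}
\|f-P_{\CF_0}f\|_\CF^2\le2\langle(1-\Theta)f,f\rangle_\CF\le2e^{-10s}\|f\|_{M^\infty}^2.
\end{equation}

Given $z=(f,\Gamma)\in\CZ(s,k)$, let $X=\{\gamma\in\Gamma:|\gamma|\le b_2s\}$. If the constant $b_2$ is large, then $T_z$ has norm at most $e^{-5s}$ on $\ell^2(\Gamma\setminus X)$, and
\[\sum_{\gamma\in X}\kappa(\gamma,y-\gamma)/m_0\ge\tfrac12e^{-4d}\qquad(|y|\le b_1s).\]
Hence $\sum_X\|A_\gamma h\|^2\ge\frac14e^{-4d}\|h\|^2$ for $h\in\CF_0$. By Lemma \ref{lem:A}, the restrictions of the $A_\gamma$, $\gamma\in X$, to $\CF_0$ satisfy the hypotheses of Lemma \ref{lem:relations} with $m=O^*(1)$ and $b=O(\log^{2d}s)$.

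\emph{Step 2: the data of $z$.} Let $T$ be the restriction of $T_z$ to $\ell^2(X)$. It has at least $k'$ singular values above $e^{-s}/2$ and at most $k$ above $e^{-4s}$.

Among finitely many vectors, choose a basis of their span with maximal volume. By Cramer's rule, it represents all of them with coefficients of modulus at most one. Apply this twice to the columns of $T$: after projecting onto the first $k'$ left singular vectors, and after projecting onto those with singular value above $e^{-4s}$. We obtain $\mu_1,\dots,\mu_{2k}\in X$, possibly with repetitions, with two properties. First, the vectors $A_{\mu_i}f$, $i\le k'$, satisfy (i), even with constant $e^{-s}/(2\#X)$. Second,
\begin{equation}\label{eq:basis}
A_\gamma f=\sum_{i\le2k}a_{\gamma i}A_{\mu_i}f+O^*(e^{-4s}),\qquad|a_{\gamma i}|\le1\qquad(\gamma\in X).
\end{equation}

Next apply Lemma \ref{lem:relations}, with $W$ spanned by the right singular vectors of $T$ whose singular values exceed $e^{-4s}$. This gives points $x_1,\dots,x_q\in X$ and coefficients $c_{lj}=O^*(1)$ such that
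\begin{equation}\label{eq:rel}
F_l=\sum_{j\le q}c_{lj}A_{x_j}\quad\text{satisfies}\quad F_lf=O^*(e^{-4s})\qquad(l\le p).
\end{equation}
After padding with zero coefficients, $p$ and $q$ are the same for all $z$, and $pq\le k(\log s)^{O(1)}$.

Partition $\CZ(s,k)$ into classes so that, within a class, each $\mu_i$ varies by at most $e^{-4s}$, and each $x_j$ and $c_{lj}$ varies by at most $\eps$. For large $s$ this needs at most $e^{21dks}$ classes.

\emph{Step 3: refinement.} Consider a subset of one class on which $f$ ranges over a set of $\CF$-diameter at most $t$, where $t\ge e^{-3s}$. We claim that it splits into at most $\exp(CdK^4k\sqrt s)$ parts of diameter at most $t\sqrt\eps$, with $C$ absolute.

Fix a member $z^0$ and mark its data with a superscript $0$. Let $Y\subset\CK$ be spanned by the vectors $A_{\mu_i^0}f^0$ and $Z_\nu A_{\mu_i^0}f^0$. Then $\dim Y\le2k(2d+1)$. Define
\[e_j(x)=(\rho(x_j^0)/m_0)^{1/2}P_Y^\perp\pi(-x)f^0,\qquad|x-x_j^0|\le\eps.\]
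Let $z$ be any member. By \eqref{eq:basis} and Lemma \ref{lem:smooth}(ii), the distribution
\[A_{x_j}f^0-\sum_ia_{x_ji}A_{\mu_i^0}f^0\]
has norm $O^*(t)$ in $\CK$. It has norm $O^*(1)$ in $M^\infty$. By Lemma \ref{lem:smooth}(i), its images under the $Z_\nu$ are also $O^*(t)$. In view of \eqref{eq:cov},
\begin{equation}\label{eq:crit}
e_j(x_j)=O^*(t),\qquad\nabla e_j(x_j)=O^*(t).
\end{equation}
Rescale the ball of radius $\eps$ to the unit ball, and apply Lemmas \ref{lem:smooth}(iii) and \ref{lem:sard}. It follows that $e_j(x_j)$ lies in one of $O^*(1)$ sets of diameter $O^*(\eps t)$, and these sets do not depend on $z$.

By Lemma \ref{lem:smooth}(ii), $F_l^0(f-f^0)=F_l(f-f^0)+O^*(\eps t)$. Together with \eqref{eq:rel}, \eqref{eq:crit} and $e^{-4s}\le\eps t$, this yields
\begin{equation}\label{eq:linear}
P_Y^\perp F_l^0(f-f^0)=-\sum_jc_{lj}^0\,e_j(x_j)+O^*(\eps t).
\end{equation}

Let $E\subset\CF_0$ be given by Lemma \ref{lem:relations}(ii) for the operators $F_l^0$ and the space $Y$. Split the members according to the sets containing $e_1(x_1),\dots,e_q(x_q)$, and according to the value of $P_E(f-f^0)$ up to precision $\eps t$. The number of parts is at most
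\[s^{O(q)}(5/\eps)^{2\dim E}\le\exp(CdK^4k\sqrt s).\]
If $f$ and $f'$ come from the same part, then \eqref{eq:linear} gives $P_Y^\perp F_l^0(f-f')=O^*(\eps t)$ for all $l$. Lemma \ref{lem:relations}(ii) and \eqref{eq:trunc} then give $\|f-f'\|_\CF=O^*(\eps t)$, which is at most $t\sqrt\eps$ for large $s$. This proves the claim.

\emph{Step 4: conclusion.} The initial diameters are $O(1)$. After at most $7\sqrt s$ refinements they are below $e^{-3s}$, and there are at most $\exp(C_1dK^4ks)$ parts. Take the tuple $(A_{\mu_i}f)_{i\le k'}$ of one member of each part. Property (ii) follows from Lemma \ref{lem:smooth}(ii).
\end{proof}

\subsection{Random windows}
\begin{proof}[Proof of Proposition \ref{prop:multi}]
Choose $C_0$ so that $n\ge2\cdot32^d(C_1dK^4+1)$. This condition does not involve $R$.

Let $\mathcal C_R$ consist of the $1/R$-separated sets having at least $m_0$ points in every closed cube of side $R-1$. This class is translation invariant and weakly compact. Each of its members contains an admissible set. Let $\mathcal B_R$ be the set of $\vec g\in\CM^n$ such that $C_\Gamma f=0$ for some $\Gamma\in\mathcal C_R$ and some nonzero $f\in M^\infty$.

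A uniformly separated set of lower density greater than $\sigma$ lies in $\mathcal C_R$ for large $R$. So by Theorem \ref{thm:known}(i), every tuple of nonzero windows outside $\bigcup_R\mathcal B_R$ is $\sigma$-universal.

In the definition of $\mathcal B_R$ we may normalize and translate so that $\|f\|_{M^\infty}=1$ and $|Vf(0)|\ge\frac12$. Weak compactness of $\mathcal C_R$ and weak$^*$ compactness in $M^\infty$ then show that $\mathcal B_R$ is closed. It remains to show that its complement is dense.

Let $h=\int\rho(y)^{1/2}\pi(y)\varphi\,d\mathsf W(y)$, where $\mathsf W$ is complex white noise. This is a Gaussian element of $\CM$, and $\E|\langle f,h\rangle|^2=\|f\|_\CK^2$ for $f\in M^\infty$. In particular $\E|Vh(y)|^2=O(\rho(y))$. Put $g_i=g_i^0+\eta h_i$, where $Vg_i^0$ has Gaussian decay, $\eta>0$, and the $h_i$ are independent copies of $h$. Almost surely,
\begin{equation}\label{eq:as}
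\int|Vg_i(y)|^2\rho(y)^{-1}(1+|y|)^{-2d-2}dy<\infty\qquad(i\in[n]).
\end{equation}

For a tuple in $\mathcal N(s,k)$, consider the event that $|\langle\psi_j,g_i\rangle|\le e^{-2s}$ for all $i$ and $j$. For each $i$, the Gaussian vector $(\langle\psi_j,g_i\rangle)_j$ has covariance at least $\eta^2e^{-3s}$. Bounding its density, we see that for large $s$ the event has probability at most
\[(\eta^{-2}e^{-s})^{nk'}\le e^{-nk's/2}.\]
The sum of these probabilities over $\mathcal N(s,k)$ is at most $e^{-ks}$. By the Borel--Cantelli lemma, almost surely only finitely many of the events occur.

Suppose now that $C_\Gamma f=0$ for some $(f,\Gamma)\in\CZ(s,k)$. Take the tuple from Proposition \ref{prop:entropy}(ii). By \eqref{eq:as} and Lemma \ref{lem:smooth}(i),
\[|\langle\psi_j,g_i\rangle|=|\langle\psi_j-A_{\mu_j}f,g_i\rangle|\le C(\vec g)\,O^*(e^{-3s}).\]
By \eqref{eq:often}, infinitely many events would then occur. So $\vec g\notin\mathcal B_R$ almost surely. Letting $\eta\to0$ along a sequence proves density.
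\end{proof}

\section{Rank inequalities for finite subsets}\label{sec:rank}
Put $\sigma=C_2^{-d}$, $n=\lceil C_0^d\sigma^{-4}\rceil$ and $\theta=4^{d+1}\sigma$. We take the absolute constant $C_2$ so large that, for every $d$,
\begin{equation}\label{eq:param}
\sigma\le\frac1{32},\qquad\exp\Big(-\frac1{64\theta}\Big)\le\frac1{4n}.
\end{equation}
Then $2\le n\le C^d$. Throughout this section, $\vec g\in\CM^n$ is a fixed $\sigma$-universal tuple.

\begin{lem}\label{lem:uniform}
Given $\alpha>0$ and $L\in\N$, there is $a>0$ such that $\|C_\Gamma f\|\ge a\|f\|_2$ for every $\alpha$-separated $\Gamma$ whose density in each $L$-cell is at least $2\sigma$.
\end{lem}
\begin{proof}
Otherwise there are such sets $\Gamma_j$ and unit vectors $f_j$ with $\|C_{\Gamma_j}f_j\|\to0$. Choose cubes $Q_j$, made of $L$-cells and with sides tending to infinity, such that $\|C_Sf_j\|\le1/j$ for every $\alpha$-separated $S$ disjoint from $Q_j$. This is possible by \cite[Theorem 12.2.1]{G}. Translating $\Gamma_j$, $f_j$ and $Q_j$ by vectors of $L\Z^{2d}$, we make the cubes disjoint.

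Let $\Gamma$ agree with $\Gamma_j$ on $Q_j$ and with $\Gamma_1$ outside the cubes, and delete the points within $\alpha$ of $\bigcup_j\partial Q_j$. The deleted points have upper density zero. So $\Gamma$ is $\alpha$-separated and $D^-(\Gamma)\ge2\sigma$. But $\|C_\Gamma f_j\|\to0$, contradicting $\sigma$-universality.
\end{proof}

The next lemma is a form of Landau's trace argument \cite{La}.

\begin{lem}\label{lem:split}
Given $\alpha,a,\eps>0$, the following holds for all large $L$. For each finite union $U$ of $L$-cells there is an orthogonal projection $P$ on $L^2(\R^d)$, of rank between $(1-\eps)|U|$ and $(1+\eps)|U|$, such that for every $\alpha$-separated $\Gamma$ the operator
\[C_\Gamma-\big(C_{\Gamma\cap U}P\oplus C_{\Gamma\setminus U}P^\perp\big)\]
has at most $\eps|U|$ singular values above $a/4$. The same is then true of $C_{\Gamma\setminus U}P$ and $C_{\Gamma\cap U}P^\perp$.
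\end{lem}
\begin{proof}
Let $Tf=\int_UVf(z)\pi(z)\varphi\,dz$, and let $P$ be the spectral projection of $T$ for $[\frac12,1]$. Then $\tr T=|U|$ and
\[|\tr P-\tr T|\le2\tr(T-T^2)=2\int_U\int_{U^c}e^{-\pi|z-z'|^2}dz\,dz'=O(|U|/L).\]
Since $P\le2T$ and $P^\perp\le2(1-T)$, the squared Hilbert--Schmidt norm of the operator in the statement is at most
\[2\sum_i\Big(\sum_{\gamma\in\Gamma\setminus U}\int_U+\sum_{\gamma\in\Gamma\cap U}\int_{U^c}\Big)|Vg_i(z-\gamma)|^2dz=O(|U|/L).\]
Both estimates follow by summing the bound for a single cell. Their constants depend only on $d$, $\alpha$ and $\vec g$.
\end{proof}

A sparse set has large rank, because otherwise its translates could be assembled into a dense set that carries no frame.

\begin{lem}\label{lem:sparse}
Given $\alpha>0$ and $L\in\N$, there is $a>0$ with the following property. If $B$ is finite, $\alpha$-separated and has density at most $4\sigma$ in each $L$-cell, then $C_B$ has at least $2\#B$ singular values that are $\ge a$.
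\end{lem}
\begin{proof}
Assume $B\ne\emptyset$. Let $\Xi$ be a Poisson process in $\R^{2d}$ of intensity $1/(8\#B)$, and consider $B+\Xi$. Its number of points in an $L$-cell $Q$ is a compound Poisson variable $N_Q$, with mean $|Q|/8$ and jumps at most $\theta|Q|$. Therefore
\[\E e^{-tN_Q}\le\exp\big(\tfrac18|Q|(-t+\tfrac12t^2\theta|Q|)\big).\]
Taking $t=1/(2\theta|Q|)$ and using \eqref{eq:param}, we get $\mathbb P(N_Q<|Q|/16)\le1/(4n)$.

Let $\alpha'<\min(\alpha,\frac14)$. The expected number of points in $Q$ lying within $\alpha'$ of $\partial Q$, or of another point of $B+\Xi$, is $O_{d,L}(\alpha')$, uniformly in $B$. Fix $\alpha'$ so that this is at most $1/(4n)$. Call $Q$ \emph{bad} if it contains such a point or if $N_Q<|Q|/16$. A cell is bad with probability at most $1/(2n)$.

Replace the contents of each bad cell by the centers of its unit cells. The resulting set $\Gamma$ is $\alpha'$-separated and has density at least $1/16\ge2\sigma$ in each $L$-cell. Lemma \ref{lem:uniform} gives a lower bound $a_0$ for $C_\Gamma$ that is independent of $B$ and $\Xi$.

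For a finite set $S$ put
\[\rk(S)=\tr\min(1,4a_0^{-2}C_S^*C_S)=\min_E\big(\dim E+4a_0^{-2}\|C_SP_E^\perp\|_\HS^2\big).\]
The second expression shows that $\rk$ is monotone, subadditive and translation invariant. Let $U$ be a large cube made of $L$-cells. By Lemma \ref{lem:split}, $C_{\Gamma\cap U}$ has at least $(1-o(1))|U|$ singular values above $a_0/2$. Hence
\[(1-o(1))|U|\le\rk(\Gamma\cap U)\le\rk(B)\,\#\big(\Xi\cap(U-B)\big)+n\sum_{\text{bad }Q\subset U}|Q|.\]
Taking expectations and letting $U$ grow gives $1\le\rk(B)/(8\#B)+\frac12$. Thus $\rk(B)\ge4\#B$. There are at most $n\#B$ nonzero singular values, so those below $a=a_0/(2\sqrt n)$ contribute at most $\#B$ to $\rk(B)$. The lemma follows.
\end{proof}

\begin{prop}\label{prop:rank}
Let $\Lambda$ be $\alpha$-separated, with density exactly $\Delta$ in each $L_0$-cell, where $L_0\in\N$. There are $a,\delta>0$ such that the following hold for all finite $B\subset\Lambda$.
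\begin{enumerate}
\item If $\Delta>1$, then $\|C_{\Lambda\setminus B}f\|\ge a\|f\|_2$ on a closed subspace of codimension at most $(1-\delta)\#B$.
\item If $\frac12\le\Delta<1$, then $\|C_Bf\|\ge a\|f\|_2$ on a subspace of dimension at least $(1+\delta)\#B$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a small $\eps>0$ and an integer $J\ge n\Delta^2/(\eps\sigma^2)$. We define scales $L_0,L_1,\dots,L_J$, each dividing the next. Given $L_j$, let $a_j$ be valid in Lemmas \ref{lem:uniform} and \ref{lem:sparse} for $(\alpha,L_j)$. Then let $L_{j+1}$ be large enough for Lemma \ref{lem:split} with $(\alpha,a_j,\eps)$. None of these choices depends on $B$.

Put $S=\Lambda\setminus B$ in case (i) and $S=B$ in case (ii). Let $u_j$ be the step function giving the density of $S$ in the $L_j$-cells. The differences $u_j-u_{j+1}$ are orthogonal in $L^2(\R^{2d})$, and agree up to sign with the corresponding differences for $B$. Hence $\sum_j\|u_j-u_{j+1}\|_2^2\le\Delta\#B$. Fix $j<J$ with
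\[\|u_j-u_{j+1}\|_2^2\le\Delta\#B/J.\]

Call an $L_{j+1}$-cell \emph{dense} if $u_{j+1}\ge3\sigma$ on it, and \emph{sparse} otherwise. We modify $S$ in every $L_j$-cell on which $|u_j-u_{j+1}|>\sigma$. If that cell lies in a dense cell, we include all of its points of $\Lambda$. Otherwise we remove them all. By Chebyshev's inequality, the new set $S'$ satisfies
\begin{equation}\label{eq:modify}
\#(S\triangle S')\le\eps\#B/n.
\end{equation}
Write $S'=S_+\sqcup S_-$, according to dense and sparse cells. The set $S_-$ is finite and satisfies the hypothesis of Lemma \ref{lem:sparse} at scale $L_j$. The union of $S_+$ with all points of $\Lambda$ in sparse cells satisfies the hypothesis of Lemma \ref{lem:uniform} at that scale.

Let $U$ be the union of the sparse cells in case (i), and of the dense cells in case (ii). In both cases $B$ has density at least $3\sigma$ in each of these cells, so $|U|\le\#B/(3\sigma)$. Take $P$ from Lemma \ref{lem:split}. Put $(P_-,P_+)=(P,P^\perp)$ in case (i) and $(P_+,P_-)=(P,P^\perp)$ in case (ii). The three lemmas give subspaces $E_\pm$ of the ranges of $P_\pm$ on which $C_{S_\pm}$ is bounded below by $3a_j/4$, such that
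\[\operatorname{codim}(E_+,\operatorname{ran}P_+)\le\eps|U|,\qquad\dim E_-\ge2\#S_--\eps|U|.\]
By Lemma \ref{lem:split} for $S'$ and by \eqref{eq:modify}, $C_S$ is bounded below by $a_j/2$ on a subspace $E$ of $E_+\oplus E_-$ of codimension at most $\eps|U|+\eps\#B$ in that sum.

In case (i) we have $\Delta|U|-\#S_-\le\#(\Lambda\setminus S')\le(1+\eps)\#B$. Therefore
\[\operatorname{codim}E\le|U|-2\#S_-+4\eps|U|+\eps\#B\le(\Delta^{-1}+O(\eps))\#B.\]
In case (ii) we have $|U|\ge\#S_+/\Delta$ and $2\ge1/\Delta$. Therefore
\[\dim E\ge|U|+2\#S_--4\eps|U|-\eps\#B\ge(\Delta^{-1}-O(\eps))\#B.\]
The implied constants depend only on $\sigma$. Take $\eps$ small and $a=\frac12\min_{j<J}a_j$.
\end{proof}

\section{A selection theorem for localized operators}\label{sec:select}
We first prove a finite selection lemma that loses a quasi-polynomial factor. Localization errors are much smaller than this loss, which lets us apply the lemma cube by cube.

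\subsection{Selection in finite dimensions}
The argument uses exchange cycles for determinants, as in Brown, Laddha, Pittu, Singh and Tetali \cite{BLPST}. It also uses the fact that expansion gives short augmenting paths, as in Jerrum and Vazirani \cite{JV}.

\begin{lem}\label{lem:cycle}
Suppose all principal minors of a square matrix $(y_{ij})$ have modulus at most one. Then $|y_{i_1i_2}y_{i_2i_3}\cdots y_{i_pi_1}|\le(p!)^p$ for distinct $i_1,\dots,i_p$.
\end{lem}
\begin{proof}
The \emph{weight} of a multiset of edges is the modulus of the product of the corresponding entries. We use induction on $p$, the case $p=1$ being clear. With $b=(p-1)!$, every cycle of length $q<p$ has weight at most $b^q$.

Let $\gamma$ be a $p$-cycle of maximal weight $W$ on the given indices. We may assume $W>b^p$. Let $\gamma'$ be any other permutation of these indices, with weight $W'$. An edge of $\gamma'$ not in $\gamma$, together with an arc of $\gamma$, forms a cycle of length less than $p$. Remove this cycle from the $2p$ edges of $\gamma$ and $\gamma'$. The rest have equal in- and out-degrees, so they decompose into cycles, of which at most one has length $p$. Hence $WW'\le Wb^p$, that is, $W'\le b^p$.

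Expanding the principal minor now gives $W\le1+(p!-1)b^p\le(p!)^p$.
\end{proof}

\begin{lem}\label{lem:rado}
Let $\CU_1,\dots,\CU_m$ be families of at most $n$ vectors each, which together form a Parseval frame for $\C^N$. Suppose $\sum_{u\in\CU_\lambda}\|u\|^2\le1-\delta$ for each $\lambda$, where $\delta>0$. Then one can choose at most one vector from each family to obtain a basis with lower frame bound $\exp(-C\log^3(2m))$, where $C=C(n,\delta)$.
\end{lem}
\begin{proof}
Let $\mathcal V_j$ be the largest volume spanned by $j$ vectors from distinct families. If a subspace $E$ is orthogonal to all families with index outside a set $B$, then $\dim E=\sum_u\|P_Eu\|^2\le\#B$. This is the condition of Rado's theorem \cite{Ra} for a basis drawn from distinct families. So $\mathcal V_N>0$.

Put $\eta=\mathcal V_N/\mathcal V_{N-1}$. In a basis attaining $\mathcal V_N$, each vector is at distance at least $\eta$ from the span of the others. Its lower frame bound is thus at least $\eta^2/N$. Since $N\le m$, it suffices to bound $\eta$ from below.

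Let $b_\lambda\in\CU_\lambda$, $\lambda\in I$, attain $\mathcal V_{N-1}$. Let $b_0$ be a unit vector orthogonal to them, and let $(f_\mu)_{\mu\in I\cup\{0\}}$ be the dual basis. Define $\beta>0$ by $nmN^2\beta^2=\delta/2$. For $\mu\in I\cup\{0\}$ and $\lambda\in[m]$, draw an arrow $\mu\to\lambda$ if $|\langle u,f_\mu\rangle|\ge\beta$ for some $u\in\CU_\lambda$.

Let $I'\subset I\cup\{0\}$ be nonempty, let $B$ be the set of endpoints of arrows from $I'$, and let $E=\operatorname{span}\{f_\mu:\mu\in I'\}$. The coefficients $\langle f,b_\mu\rangle$ of a vector $f\in E$ have modulus at most $\|f\|$. So $\|P_Eu\|\le N\beta$ whenever $u\in\CU_\lambda$ and $\lambda\notin B$. Consequently
\[\#I'=\sum_u\|P_Eu\|^2\le(1-\delta)\#B+\delta/2,\]
which gives $\#B\ge(1+\delta/2)\#I'$. Iterating from $\{0\}$, we must leave $I$ after $\ell=O_\delta(\log2m)$ steps. So there is a path
\[0=\lambda_0\to\lambda_1\to\dots\to\lambda_\ell\]
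with distinct vertices, where $\lambda_1,\dots,\lambda_{\ell-1}\in I$ and $\lambda_\ell\notin I$.

Let $u_j\in\CU_{\lambda_j}$ witness the $j$-th arrow, and put $u_0=u_\ell/\eta$. Consider the matrix $y_{ij}=\langle u_j,f_{\lambda_i}\rangle$, $0\le i,j<\ell$. A principal minor is the factor by which the determinant of the basis $(b_\mu)$ changes when the corresponding $b_{\lambda_j}$ are replaced by $u_j$. If $b_0$ is not replaced, its modulus is at most one by the definition of $\mathcal V_{N-1}$. If $b_0$ is replaced, its modulus is at most $\mathcal V_N/(\eta\mathcal V_{N-1})=1$. Lemma \ref{lem:cycle} gives $\beta^\ell/\eta\le(\ell!)^\ell$, which is the required bound.
\end{proof}

\begin{cor}\label{cor:finite}
Let $X$ be a finite set. On $\ell^2(X\times[n])$ let $M=M_0+D$, where $M_0\ge0$ and $D$ is diagonal with positive entries. Suppose $\tr(M^{-1}D1_{\{\lambda\}})\le r-\delta$ for each $\lambda\in X$. Then some $r$-selector $\Sigma$ satisfies
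\[M\le\exp\big(C\log^3(2+\#X)\big)(M_0+D1_\Sigma),\qquad C=C(n,\delta).\]
\end{cor}
\begin{proof}
For each $\lambda$ take $r$ copies of the family $\{r^{-1/2}M^{-1/2}D^{1/2}e_{\lambda,i}\}_{i\in[n]}$. Write $M^{-1/2}M_0M^{-1/2}$ as a sum of $2n\#X$ operators $uu^*$ with $\|u\|^2\le\frac12$, and regard each such $u$ as a further family. Apply Lemma \ref{lem:rado}. Over each $\lambda$ at most $r$ coordinates are chosen, each at most $r$ times. Extend them to an $r$-selector.
\end{proof}

\subsection{Improving a selector in one cube}
Assume the hypotheses of Theorem \ref{thm:select}. After rescaling we may suppose $\|H\|\le1$. From here on, constants may depend on $\Lambda,H,n,a,\delta$, but not on the cube or the selector.

Let $Q$ be a half-open cube of side $L$, and put $X=\Lambda\cap Q$. Let $Q_0$ and $Q^-$ be the concentric half-open cubes of sides $3L/4$ and $L/2$. Put $T_Q=1_{Q_0}H1_Q$. The next lemma gains control of all coordinates over $Q^-$ while keeping control of those already selected.

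\begin{lem}\label{lem:cube}
Fix $p\ge3$ and let $L$ be sufficiently large. For every $r$-selector $\Sigma$ over $X$ there is an $r$-selector $\Sigma'$ over $X$ such that, on $\ell^2(X\times[n])$,
\[1_\Sigma+1_{Q^-}\le\exp(\log^{p+2}L)\,(T_Q^*T_Q+1_{\Sigma'})+\exp(-\log^pL).\]
\end{lem}
\begin{proof}
We have $\#X=O(L^{2d})$. So the loss in Corollary \ref{cor:finite}, with $\delta/2$ in place of $\delta$, is at most $K_L=\exp(C\log^3L)$. With a large constant $C_3$, set
\[\beta=\frac{\exp(-\log^pL)}{4K_L},\qquad\zeta=\beta L^{-2d-1},\qquad J=\lceil C_3\log L\rceil,\qquad\tau=\beta^2\zeta^J.\]
Then $\log(1/\tau)=O(\log^{p+1}L)$.

\emph{Step 1: scaling.} We choose weights by a variational principle of the kind used by Barthe \cite{Ba} and Forster \cite{Fo}. For $t\in(0,1]^X$, let $D$ be diagonal, with entry $t_\lambda$ at $(\lambda,i)\in\Sigma$ and entry $\beta t_\lambda$ at $(\lambda,i)\notin\Sigma$. Put
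\[M=\tau+T_Q^*T_Q+D.\]
The function $\log\det M-(r-\delta/2)\sum_\lambda\log t_\lambda$ tends to infinity when some $t_\lambda\to0$. Fix a minimizer $t$. Differentiating in $\log t_\lambda$ gives
\begin{equation}\label{eq:kkt}
\tr(M^{-1}D1_{\{\lambda\}})\le r-\delta/2,\quad\text{with equality if }t_\lambda<1.
\end{equation}

\emph{Step 2: the weights on $Q^-$ are at least $\zeta^J$.} For $j\le J$, let $Q_j$ be the concentric cube of side $3L/4-2j\sqrt L$. Then $Q_J\supset Q^-$. Consider the decreasing sets
\[B_j=\{\lambda\in X\cap Q_j:t_\lambda<\zeta^j\}.\]
We show that $B_J$ is empty.

Fix $j<J$ and write $B=B_{j+1}$. Let $E\subset\ell^2(B\times[n])$ be the spectral subspace of the compression of $H$ for the eigenvalues below $a$. By hypothesis, $\dim E\le(r-\delta)\#B$. For every $f$ we have
\[a\|1_Bf\|^2\le\langle H1_Bf,1_Bf\rangle+\|P_Ef\|^2\le2\langle Hf,f\rangle+2\|1_{\Lambda\setminus B}f\|^2+\|P_Ef\|^2.\]
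Hence $\widetilde H=H+1_{\Lambda\setminus B}+P_E$ satisfies $a/3\le\widetilde H\le3$.

In the series $\widetilde H^{-1}=\frac13\sum_i(1-\widetilde H/3)^i$, keep the terms with $i<L^{1/4}$. Then replace $H$ by an approximant of propagation at most $L^{1/4}$. The error is at most $\exp(-L^c)$ for some $c>0$. Since the range of $P_E$ is supported over $B$, the resulting operator sends vectors supported over $B$ to vectors supported over $Q_j$. Taking adjoints, we find
\[\|1_B\widetilde H^{-1}(1-1_{Q_j})\|\le\exp(-L^c).\]

Let $f\in\ell^2(X\times[n])$ be orthogonal to $E$ and vanish over $B_j\setminus B$. From $1_Bf=1_B\widetilde H^{-1}\widetilde Hf$ we obtain
\[\|1_Bf\|\le\frac3a\big(\|T_Qf\|+\|1_{Q_j\setminus B_j}f\|\big)+3\exp(-L^c)\|f\|.\]
Over $Q_j\setminus B_j$ we have $D\ge\beta\zeta^j$, while over $B$ we have $D\le\zeta^{j+1}$. Also $\exp(-L^c)\le\tau$ for large $L$. It follows that
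\[\langle D1_Bf,f\rangle\le CL^{-2d-1}\langle Mf,f\rangle.\]
This holds on a subspace of codimension at most $\dim E+n\#(B_j\setminus B)$, and $D1_B\le M$ on the whole space. By the min-max principle and the equality in \eqref{eq:kkt},
\[(r-\delta/2)\#B=\tr(M^{-1}D1_B)\le(r-\delta)\#B+n(\#B_j-\#B)+O(1/L).\]
In other words,
\[\#B_{j+1}\le\frac n{n+\delta/2}\,\#B_j+O(1/L).\]
Since $\#B_0=O(L^{2d})$, a large $C_3$ gives $\#B_J<1$.

\emph{Step 3: rounding.} By \eqref{eq:kkt} and Corollary \ref{cor:finite}, there is an $r$-selector $\Sigma''$ with
\[M\le K_L(\tau+T_Q^*T_Q+D1_{\Sigma''}).\]
Let $\Sigma'$ agree with $\Sigma''$ over the points where $\beta t_\lambda>\tau$, and with $\Sigma$ over the others. Over the latter points, the entries of $D$ outside $\Sigma$ are at most $\tau$. So $D1_{\Sigma''}\le\tau+1_{\Sigma'}$, and
\[D\le M\le K_L(2\tau+T_Q^*T_Q+1_{\Sigma'}).\]
On $\Sigma\setminus\Sigma'$ we have $D\ge\tau/\beta$ by construction. By Step 2, the same bound holds for all coordinates over $Q^-$. Hence
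\[1_\Sigma+1_{Q^-}\le1_{\Sigma'}+\frac{2\beta}\tau D\le\frac2\tau(T_Q^*T_Q+1_{\Sigma'})+4K_L\beta.\]
For large $L$ this implies the assertion.
\end{proof}

\subsection{Patching}
\begin{proof}[Proof of Theorem \ref{thm:select}]
Put $\Psi_\Sigma(f)=\|Hf\|^2+\|1_\Sigma f\|^2$. Consider the $4^d$ tilings of $\R^{2d}$ obtained by translating the $L$-cells by the vectors of $\frac L2\{0,1\}^{2d}$. Let $U_m$ be the union of the cubes $Q^-$ of the $m$-th tiling. The sets $U_m$ cover $\R^{2d}$. Comparing $H$ with an operator of propagation less than $L/8$ shows that, for each tiling,
\[\sum_Q\|T_Qf\|^2\le2\|Hf\|^2+\exp(-L^c)\|f\|^2.\]

Start from any $r$-selector $\Sigma_0$. For $m=1,\dots,4^d$, obtain $\Sigma_m$ from $\Sigma_{m-1}$ by applying Lemma \ref{lem:cube} with $p=3m$ in every cube of the $m$-th tiling. Summing over the cubes gives, for large $L$,
\[\Psi_{\Sigma_{m-1}}(f)+\|1_{U_m}f\|^2\le N_m\Psi_{\Sigma_m}(f)+\eps_m\|f\|^2,\]
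where $N_m=3\exp(\log^{3m+2}L)$ and $\eps_m=2\exp(-\log^{3m}L)$. For large $L$ we also have $N_1\cdots N_{m-1}\eps_m\le1/L$. By induction,
\[\sum_{l\le m}\|1_{U_l}f\|^2\le N_1\cdots N_m\Psi_{\Sigma_m}(f)+\frac mL\|f\|^2.\]
At $m=4^d$ the left side is at least $\|f\|^2$. Fix a large $L>2\cdot4^d$ and put $\Sigma=\Sigma_{4^d}$. Since $H^2\le H$, we conclude that $\|f\|^2\le C\langle(H+1_\Sigma)f,f\rangle$.
\end{proof}

\section{Full Gabor frames and full Riesz sequences for arbitrary point sets}\label{sec:full}

\begin{proof}[Proof of Theorem A]
Take $\sigma$ and $n$ as in Section \ref{sec:rank}. Let $\vec g\in\CM^n$ be $\sigma$-universal, with nonzero entries. Such tuples are residual by Proposition \ref{prop:multi}. The density conditions are necessary by Theorem \ref{thm:known}(ii), so we prove that they are sufficient. Note that for uniformly separated $\Lambda$, the Gram operator $G=C_\Lambda C_\Lambda^*$ is localized, by \eqref{eq:decay} and Schur's test.

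(i) Suppose $D^-(\Lambda)>1$. For a large integer $L_0$, every $L_0$-cell contains at least $L_0^{2d}+1$ points. Keep exactly that many in each cell. It suffices to treat this subset, since the discarded points can afterwards be put in $\Lambda_1$. So we may assume that Proposition \ref{prop:rank}(i) applies to $\Lambda$.

Let $H$ be the projection onto the orthogonal complement of the range of $C_\Lambda$. Since $G(\Lambda,\vec g)$ is a frame, $(1-G/\|G\|)^m$ converges to $H$ in norm at a geometric rate. Take $m=\lfloor\sqrt w\rfloor$ and replace $G$ by an approximant of propagation at most $\sqrt w$. This shows that $H$ is localized.

Let $0<a'<\frac12$. Suppose that $c$ is supported over a finite set $B$ and $\|Hc\|^2\le a'\|c\|^2$. Write $c-Hc=C_\Lambda f$. Then
\[\|c\|^2\le2\|C_\Lambda\|^2\|f\|_2^2,\qquad\|C_{\Lambda\setminus B}f\|^2\le\|Hc\|^2\le2a'\|C_\Lambda\|^2\|f\|_2^2.\]
Thus $c\mapsto f$ is injective on the spectral subspace of the compression of $H$ for eigenvalues below $a'$. If $a'$ is small, its image meets the subspace of Proposition \ref{prop:rank}(i) only in $0$. So there are at most $(1-\delta)\#B$ such eigenvalues.

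Theorem \ref{thm:select} with $r=1$ gives a $1$-selector $\Sigma$ and $b>0$ with $H+1_\Sigma\ge b$. Put $\Lambda_i=\{\lambda:(\lambda,i)\in\Sigma\}$. Since $HC_\Lambda=0$,
\[\sum_{i=1}^n\sum_{\lambda\in\Lambda_i}|\langle f,\pi(\lambda)g_i\rangle|^2=\langle(H+1_\Sigma)C_\Lambda f,C_\Lambda f\rangle\ge b\|C_\Lambda f\|^2.\]
The left side is also at most $\|C_\Lambda f\|^2$. Hence $G_F(\Lambda,\vec g)$ is a frame.

(ii) Suppose $D^+(\Lambda)<1$. For a large integer $L_0$, every $L_0$-cell contains at most $L_0^{2d}-1$ points. Add centers of empty unit cells until each $L_0$-cell contains exactly that many. The enlarged set is uniformly separated. Subfamilies of Riesz sequences are Riesz sequences, so we may assume that Proposition \ref{prop:rank}(ii) applies to $\Lambda$.

The compression of $G$ to $\ell^2(B\times[n])$ is $C_BC_B^*$. It has at most $(n-1-\delta)\#B$ eigenvalues below $a^2$. Theorem \ref{thm:select} with $H=G$ and $r=n-1$ gives an $(n-1)$-selector $\Sigma$ and $b>0$ with $G+1_\Sigma\ge b$. The sets $\Lambda_i=\{\lambda:(\lambda,i)\notin\Sigma\}$ partition $\Lambda$. Testing on sequences that vanish on $\Sigma$ gives
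\[b\|c\|^2\le\Big\|\sum_{i=1}^n\sum_{\lambda\in\Lambda_i}c_\lambda\pi(\lambda)g_i\Big\|_2^2\le\|G\|\,\|c\|^2\qquad(c\in\ell^2(\Lambda)).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $\Lambda$ be a union of $m$ sets that are $\alpha$-separated. Put $z_j=j\alpha e_1/(8m)$ for $j\in[m]$, where $e_1$ is the first coordinate vector. Enumerate $\Lambda$. We choose $j(\lambda)\in[m]$ successively so that $\lambda+z_{j(\lambda)}$ is at distance at least $\alpha/(16m)$, in the maximum norm, from all points placed earlier. Only points at distance less than $\alpha/2$ from $\lambda$ can interfere. There are at most $m-1$ of them, and each excludes at most one value of $j$. So a choice is always available.

The shifted set is uniformly separated and has the same densities as $\Lambda$. Apply Theorem A to it. Since $\pi(\lambda+z_j)g_i$ is a unimodular multiple of $\pi(\lambda)\pi(z_j)g_i$, we obtain full Gabor systems on $\Lambda$ with the $mn$ windows $\pi(z_j)g_i$. Necessity is again Theorem \ref{thm:known}(ii).
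\end{proof}

\begin{rmk}\label{rmk:m}
Let $\Gamma$ be a lattice of density $2/m$. Replace each $\gamma\in\Gamma$ by a cluster of $m$ nearby points that shrinks to $\gamma$ as $|\gamma|\to\infty$. The resulting set $\Lambda$ has density two and is a union of $m$ uniformly separated sets. Moreover $\Gamma$ is a weak limit of its translates. Suppose some full Gabor system on $\Lambda$ with $N$ Schwartz windows $\vec h$ is a frame. Then $G(\Lambda,\vec h)$ is a frame, and so is $G(\Gamma,\vec h)$ by Theorem \ref{thm:known}(i). The density theorem \cite{CDH} forces $N\ge m/2$. Thus, for fixed $d$, the number of windows in Corollary \ref{cor:all} has the optimal order in $m$.
\end{rmk}

\end{document}
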